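\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\vep}{\varepsilon}

\title[Exponential mixing for singular flows]{A countable tower for singular flows, and exponential mixing after almost every time change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a countable tower with exponential tails for every physical measure of a sectional-hyperbolic attracting set, in any dimension. The tails come from the upper semi-continuity of entropy at the singularities.

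We then prove that every flow with such a tower mixes exponentially after almost every $C^\infty$ time change. Consequently, exponential mixing is $C^\infty$ dense among Lorenz-like attractors, hyperbolic attractors and Anosov flows of every dimension. No smoothness of the stable foliation is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

\subsection{Singular flows}

Let $X$ be a $C^2$ vector field on a closed Riemannian manifold $M$, with flow $\phi_t$. Let $U$ be open with $\phi_t(\overline U)\subset U$ for $t>0$. The attracting set $\Lambda=\bigcap_{t\ge0}\phi_t(U)$ is \emph{sectional-hyperbolic} if its singularities are hyperbolic and there is a dominated splitting $T_\Lambda M=E^s\oplus E^{cu}$, with $\dim E^{cu}\ge2$, such that $E^s$ is uniformly contracted and the area of every $2$-plane in $E^{cu}$ is uniformly expanded. The Lorenz attractor is the basic example. Anosov flows and non-trivial hyperbolic attractors are examples without singularities. Such a set supports finitely many \emph{physical measures}, that is, invariant probabilities whose basins have positive volume \cite{APPV,LY,A}.

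The finer ergodic theory of these sets has mostly been developed by passing to cross sections and then to a one-dimensional map. Shi, Yang and Yang \cite{SYY} point out the price of that reduction: it calls for linearization, for a regular stable foliation, and for $\dim E^{cu}=2$. They introduce instead a countable partition adapted to the flow speed, and use it to bound the entropy that can be lost at a singularity. On sectional-hyperbolic sets no entropy is lost \cite{PYY}. We turn this information on entropy into a countable Markov structure in any dimension, and then study the rate of mixing.

\subsection{Mixing rates for flows}

An invariant probability $\mu$ is \emph{exponentially mixing} if for each $\gamma\in(0,1]$ there are $C,c>0$ such that, for all $v_1,v_2\in C^\gamma(M)$ and $t\ge0$,
$$
\Big|\int v_1\cdot v_2\circ\phi_t\,d\mu-\int v_1\,d\mu\int v_2\,d\mu\Big|\le Ce^{-ct}\|v_1\|_{C^\gamma}\|v_2\|_{C^\gamma}.
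$$
Mixing hyperbolic flows need not have this property \cite{R,P}, and it is an old question whether typical ones do. For Anosov flows, exponential mixing is known when suitable invariant foliations are $C^1$ and a non-integrability condition holds \cite{D98,BW}, in the contact case \cite{Liv}, and for smooth mixing flows in dimension three \cite{T18,TZ}. Dolgopyat \cite{D00} proved it for generic H\"older roof functions over a subshift, but his perturbations are not smooth. For a smooth open and dense set of Axiom~A flows, Field, Melbourne and T\"or\"ok \cite{FMT} obtained a superpolynomial rate.

The picture for singular flows is similar. Ara\'ujo and Melbourne proved exponential mixing for Lorenz attractors with a $C^{1+\alpha}$ stable foliation \cite{AM16}. Without that hypothesis they obtained a superpolynomial rate, open and densely, when $\dim E^{cu}=2$ \cite{AM19}. Recently Li and Liu \cite{LL} established rapid (superpolynomial) mixing for open and dense star flows. To our knowledge, the density of exponential mixing in the smooth topology was unknown both for singular-hyperbolic attractors in dimension three and for Anosov flows in dimension at least four. We prove it for all sectional-hyperbolic attracting sets.

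\subsection{Statement of results: the tower}

Let $\cA$ be a countable alphabet and $T$ the shift on $\Sigma=\cA^{\mathbb N}$. Let $g>0$ satisfy $\sum_a g(az)=1$, and let $m$ be a probability with $\int\sum_a g(az)v(az)\,dm(z)=\int v\,dm$ for all bounded measurable $v$. Bernoulli measures are the simplest case. We write $R_n=\sum_{i<n}R\circ T^i$ and $g_n=\prod_{i<n}g\circ T^i$.

\begin{definition}\label{d.tower}
A \emph{tower} for $X$ consists of $(\Sigma,m)$ and maps $\pi:\Sigma\to M$, $R:\Sigma\to[1,\infty)$ such that, for some $C,\lambda,\eta>0$:
\begin{enumerate}[label=(\Roman*)]
\item $\int e^{\lambda R}\,dm<\infty$;
\item $d(\phi_{R(x)+t}\pi x,\phi_t\pi Tx)\le Ce^{-\lambda t}$ for all $x$ and $t\ge0$;
\item if $x,y$ share their first $n\ge1$ letters, then
\begin{gather*}
|R(x)-R(y)|+|\log g(x)-\log g(y)|\le Ce^{-\lambda n},\\
d(\phi_t\pi x,\phi_t\pi y)\le Ce^{-\lambda(R_n(x)-t)}\quad\text{for }0\le t\le R_n(x);
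\end{gather*}
\item for each $t_0\ge0$ there is $C(t_0)$ such that, for all $p\in M$ and $t\ge t_0$,
$$m\{x: d(\phi_s\pi x,\phi_sp)\le\eta\text{ for all }s\in[t_0,t]\}\le C(t_0)e^{-\lambda t}.$$
\end{enumerate}
\end{definition}

The map $\pi$ need not be injective. By Lemma~\ref{l.measure}, for $m$-almost every $x$ the point $\pi x$ lies in the basin of one and the same invariant measure. We say that the tower \emph{carries} this measure.

\begin{main}[The tower]\label{m.tower}
Every physical measure supported on a sectional-hyperbolic attracting set of a $C^2$ vector field is carried by a tower, with $m$ a Bernoulli measure.
\end{main}

\subsection{Statement of results: time changes}

For a smooth function $\rho>0$, the field $X/\rho$ has the same orbits as $X$. It preserves $\mu^\rho=\rho\mu/\int\rho\,d\mu$ whenever $X$ preserves $\mu$, and the two measures have the same basin. In Section~\ref{s.random} we define an explicit probability $\PP$, depending only on $M$, whose support is a compact set of non-negative functions in $C^\infty(M)$.

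\begin{main}[Almost every time change]\label{m.random}
Let $\mu$ be carried by a tower for $X$, and let $\vep>0$. For $\PP$-almost every $\xi$, and $\rho=1+\vep\xi$, the measure $\mu^\rho$ is exponentially mixing for $X/\rho$.
\end{main}

\subsection{Applications: singular attractors, and hyperbolic flows}

Our main result combines the two theorems.

\begin{main}\label{m.main}
Let $\Lambda$ be a sectional-hyperbolic attracting set of a $C^r$ vector field $X$, $2\le r\le\infty$, in any dimension. Then:
\begin{enumerate}[label=(\Roman*)]
\item for every $\vep>0$ and $\PP$-almost every $\xi$, all the physical measures of $X/(1+\vep\xi)$ in $\Lambda$ are exponentially mixing;
\item in particular, $X$ is a $C^r$ limit of vector fields with the same orbits, all of whose physical measures in $\Lambda$ are exponentially mixing.
\end{enumerate}
\end{main}

\begin{maincor}\label{m.anosov}
In every dimension, the Anosov flows whose physical measures are exponentially mixing are $C^\infty$ dense among Anosov flows. On a connected manifold with a volume form, exponential mixing of the volume is $C^\infty$ dense among the Anosov flows which preserve it.
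\end{maincor}

\begin{main}\label{m.axiomA}
Let $\mu$ be the equilibrium state of a H\"older potential on a hyperbolic basic set which is not a single orbit. Then the conclusion of Theorem~\ref{m.random} holds for $\mu$.
\end{main}

These results give full measure and density. We do not prove openness, and we do not decide whether any particular flow mixes exponentially.

\begin{question}
Do the vector fields given by Theorem~\ref{m.main} lie in the closure of a $C^\infty$ open set of exponentially mixing ones?
\end{question}

Several ingredients are borrowed. Measuring distances in units of the flow speed is due to Liao \cite{Liao}, and is the guiding idea of \cite{SYY}. Our good times are a form of the hyperbolic times of \cite{ABV}. Bounding volume by entropy is a standard technique, see \cite{CCE}. Removing densities in small portions comes from the coupling method \cite{Y,KKM}. The passage from twisted operators to correlations follows \cite{P,D98}. Random perturbations of the roof were used by Tsujii \cite{T08} for expanding semiflows, and by Gossart \cite{G} for flat traces.

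The new step in Theorem~\ref{m.random} replaces the usual non-integrability condition. At frequency $b$ only orbit segments of length $O(\log b)$ matter. Such a segment is very sparse at the scales where a $C^\infty$ perturbation can still randomize the phase. So, with exponentially high probability, a second segment meets a bump function which the first one misses, and their phases decorrelate.

\subsection{Structure of the paper}

Section~\ref{s.pre} collects preliminaries. Sections~\ref{s.good} and~\ref{s.tower} prove Theorem~\ref{m.tower}. Section~\ref{s.random}, which is independent of them, proves Theorem~\ref{m.random}. The applications are in Section~\ref{s.app}, and the appendix proves a criterion for exponential mixing.

\section{Preliminaries}\label{s.pre}

Throughout, $L\ge1$ bounds $|X|$ and $\|\nabla X\|$. So $\phi_t$ is $e^{L|t|}$-Lipschitz, and $\log|X|$ is $L$-Lipschitz along regular orbits. The constants $C,c>0$ may change from line to line.

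\subsection{Sectional-hyperbolic attracting sets}

On $\Lambda$ we have $X\in E^{cu}$, since a non-zero stable component of $X$ would be unbounded in the past. After multiplying $X$ by a constant and shrinking $U$, the following known facts hold for some $\lambda>0$.

\begin{enumerate}[label=(S\arabic*)]
\item (\cite{AM17}, and domination.) $E^s$ extends to a continuous invariant bundle near $\overline U$, tangent to an invariant foliation $W^s$. The bundle $E^{cu}$ extends continuously, and a narrow open cone field around it is strictly invariant under $D\phi_t$ for $t\ge1$. Subspaces and disks of dimension $\dim E^{cu}$ tangent to this cone are called \emph{horizontal}. The forward images of a horizontal subspace approach $E^{cu}$ uniformly. Between times $s\le t$ their $2$-planes, and hence their volumes, are expanded by at least $C^{-1}e^{\lambda(t-s)}$. For $p'\in W^s_{\rm loc}(p)$ and $t\ge0$ we have $d(\phi_tp,\phi_tp')\le Ce^{-\lambda t}d(p,p')$. If $X(p)\ne0$ lies in a horizontal subspace, domination also gives
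\begin{equation}\label{e.dom}
d(\phi_tp,\phi_tp')\le C\,d(p,p')\,|X(\phi_tp)|/|X(p)|.
\end{equation}
\item (\cite[Section 2]{ABV}, \cite[Section 6]{AM19}.) The forward images of horizontal disks of bounded $C^2$ geometry have uniformly H\"older tangent bundles. The local stable holonomies between such disks are bi-H\"older and absolutely continuous, and the logarithms of their Jacobians are H\"older, with uniform constants.
\item (\cite{PYY}.) The map $\phi_1|_\Lambda$ is entropy expansive. Hence $\nu\mapsto h_\nu(\phi_1)$ is upper semi-continuous on its invariant measures.
\end{enumerate}

A \emph{section disk} is a compact $C^2$ disk $D\subset U$, nowhere tangent to $X$, such that every $T_yD\oplus\mathbb RX(y)$ is horizontal. For regular $q\in\Lambda$, let $D_q(\delta)$ be the image under $\exp_q$ of the closed $\delta$-ball in $E^{cu}(q)\cap X(q)^\perp$. It is a section disk for small $\delta$. Near $q$ there are a continuous projection $P_q$ to this disk and a continuous function $\zeta_q$, with $\zeta_q(q)=0$, defined by
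$$\phi_{\zeta_q(p)}(p)\in W^s_{\rm loc}(P_qp).$$
All this is uniform for $q$ away from $\Sing(X)$.

\subsection{Towers and time changes}

Fix a tower. By (III), $g_n(wz)$ is uniformly comparable to the measure $m[w]$ of the cylinder of the $n$-letter word $w$. Hence $m[uw]$ is uniformly comparable to $m[u]m[w]$. With (I) this gives $\int e^{\lambda R_n}dm\le C^n$. Summing (II) gives
\begin{equation}\label{e.shadow}
d(\phi_{R_n(x)+t}\pi x,\phi_t\pi T^nx)\le Ce^{-\lambda t}\qquad(n,t\ge0).
\end{equation}
In particular, replacing $(T,R)$ by $(T^n,R_n)$ yields another tower.

Let $S_t$ be the suspension semiflow of $T$ with roof $R$. Let $m^R$ be its natural ergodic probability, and put $\Pi(x,r)=\phi_r\pi x$. By \eqref{e.shadow},
\begin{equation}\label{e.semi}
d(\phi_{t+\tau}\circ\Pi,\ \phi_\tau\circ\Pi\circ S_t)\le Ce^{-\lambda\tau}\qquad(t,\tau\ge0).
\end{equation}

\begin{lemma}\label{l.measure}
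The limit $\mu=\lim_{\tau\to\infty}(\phi_\tau\circ\Pi)_*m^R$ exists and is invariant. Its basin contains $\pi x$ for $m$-almost every $x$.
\end{lemma}

\begin{proof}
Let $v$ be Lipschitz. By \eqref{e.semi}, the integrals of $v\circ\phi_\tau\circ\Pi$ are Cauchy in $\tau$. Also, the time averages of $v$ along the orbit of $\pi x$ are asymptotically within $O(e^{-\lambda\tau})$ of those of $v\circ\phi_\tau\circ\Pi$ under $S_t$. Apply Birkhoff's theorem and let $\tau\to\infty$.
\end{proof}

For a Lipschitz function $\psi$ put
$$
R^\psi(x)=\lim_{\tau\to\infty}\Big(\int_0^{R(x)+\tau}\psi(\phi_t\pi x)\,dt-\int_0^\tau\psi(\phi_t\pi Tx)\,dt\Big).
$$
This is linear in $\psi$. Its Birkhoff sums telescope, so \eqref{e.shadow} gives, uniformly in $n$ and $\tau\ge0$,
\begin{equation}\label{e.roof}
R^\psi_n(x)=\int_0^{R_n(x)+\tau}\psi(\phi_t\pi x)\,dt-\int_0^\tau\psi(\phi_t\pi T^nx)\,dt+O(\operatorname{Lip}(\psi)e^{-\lambda\tau}).
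\end{equation}

\begin{lemma}\label{l.change}
Let $\rho\ge1$ range over a bounded subset of $C^2(M)$. After replacing $T$ by a fixed power, $(\Sigma,m,\pi,R^\rho)$ satisfies {\rm(I)--(III)} for $X/\rho$, with uniform constants, and it carries $\mu^\rho$.
\end{lemma}

\begin{proof}
The flow of $X/\rho$ takes $p$ to $\phi_tp$ in time $A(p,t)=\int_0^t\rho(\phi_sp)\,ds$. By \eqref{e.roof}, $R^\rho_n=A(\pi x,R_n)+O(1)$. This gives (I), and gives $R^\rho\ge1$ after passing to a power. Also
$$A(\pi x,R(x)+t)=R^\rho(x)+A(\pi Tx,t)+O(e^{-\lambda t}),$$
which gives (II).

Let $x,y$ share $n$ letters. Integrating (III) yields $|A(\pi x,t)-A(\pi y,t)|\le Ce^{-\lambda(R_n(x)-t)}$ for $t\le R_n(x)$. This gives the new estimate on distances. Using \eqref{e.roof} for $R^\rho$ itself, we get
$$|R^\rho(x)-R^\rho(y)|\le Ce^{-\lambda\tau}+Ce^{-\lambda n+L\tau}\qquad(\tau\ge0),$$
and we take $\tau=\lambda n/2L$. Finally, $\mu$ and $\mu^\rho$ have the same basin.
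\end{proof}

\subsection{Twisted transfer operators}

Put $\theta=e^{-\lambda}$. Give $\Sigma$ the metric $\theta^n$, where $n$ is the number of common initial letters. Let $\|\cdot\|$ denote the norm of bounded Lipschitz functions on $\Sigma$, and also the operator norm. Define
$$\cL_sv(z)=\sum_a g(az)e^{-sR(az)}v(az).$$
By (I) and (III), $\cL_s$ is holomorphic near a strip $|\operatorname{Re}s|\le\sigma_0$. For $s$ in this strip and $b\in\mathbb R$ one has the usual estimates
\begin{gather}
\|\cL_s^n\|\le(1+|s|)C^n,\qquad \|\partial_s\cL_s\|\le C(1+|s|),\label{e.crude}\\
\|\cL_{ib}^nv\|\le C(1+|b|)\big(\theta^n\|v\|+\|v\|_{L^1(m)}\big).\label{e.LY}
\end{gather}
They follow from $|R_n(wz)-R_n(wz')|\le Cd(z,z')$, the same bound for $\log g_n$, and $g_n(wz)\le Cm[w]$. Each $\cL_{ib}$ is quasi-compact. The operator $\cL_0$ has a spectral gap, with the constants as leading eigenspace; see \cite{AD}.

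\begin{proposition}\label{p.criterion}
Assume {\rm(I)--(III)}. Suppose there are $K,c>0$ such that for every large integer $j$ there is $n\in[\log j,K\log j]$ with
$$\|\cL_{ib}^n\|\le e^{-cn}\quad\text{for all }b\in[j-2,j+2].$$
Then the measure carried by the tower is exponentially mixing.
\end{proposition}

The proof is in the appendix.

\section{Good times and branches}\label{s.good}

In this section and the next, $\Lambda$ is a sectional-hyperbolic attracting set and $\lambda$ is the constant in (S1). We call $t$ a \emph{$\kappa$-good time} for $y$ if
$$|X(\phi_sy)|\ge\kappa e^{-\lambda(t-s)/4}\quad\text{for all }0\le s\le t.$$

\subsection{Entropy and the frequency of good times}

Let $\Phi=\log|\det D\phi_1|_{E^{cu}}|$, extended continuously to $\overline U$. Let $\Phi_n$ be its Birkhoff sums, and $B_n(y,\eta)$ the Bowen balls, for $\phi_1$. By (S1), the Jacobian of $\phi_n$ on a horizontal subspace is $e^{\Phi_n+o(n)}$, uniformly. In particular $\Phi_n\ge\lambda n-o(n)$.

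\begin{lemma}\label{l.volume}
For each $\gamma>0$ there is $\eta>0$ such that, for every section disk $D$, $y\in D$ and $n\ge1$,
$$\Leb_D(B_n(y,\eta)\cap D)\le C(D,\gamma)\,e^{\gamma n-\Phi_n(y)}.$$
\end{lemma}

\begin{proof}
Flow $D$ for a short time to get a horizontal disk $\hat D$. Cover $\hat D$ by finitely many pieces whose secants, read in charts, lie in the cone. Let $\eta$ be small, independently of $D$. By strict invariance of the cone, the secants of the part of a piece lying in $B_n(y,2\eta)$ stay in the cone for $n$ iterates. So the $n$th image of that part lies in a Lipschitz graph over a small ball, and has bounded volume. The Jacobian of $\phi_n$ on that part is at least $C^{-1}e^{\Phi_n(y)-\gamma n}$. Finally, $\hat D\cap B_n(y,2\eta)$ contains $\phi_{[0,c]}(D\cap B_n(y,\eta))$ for some $c=c(D,\eta)>0$.
\end{proof}

\begin{lemma}\label{l.good}
For every small enough $\kappa>0$ there is $\gamma>0$ such that, for every section disk $D$,
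$$
\Leb_D\{y:\text{fewer than $n/2$ of the times $1,\dots,n$ are $\kappa$-good for }y\}\le C(D)e^{-\gamma n}.
$$
\end{lemma}

\begin{proof}
Let $\nu$ be a $\phi_1$-invariant probability on $\Lambda$. At almost every regular point the flow direction has exponent zero, so the other exponents in $E^{cu}$ are positive. Ruelle's inequality for the regular part of $\nu$, and volume expansion at the singularities, give
$$h_\nu(\phi_1)-\int\Phi\,d\nu\le-\lambda\,\nu(\Sing(X)).$$
Put $\vep_0=\frac14(1+4L/\lambda)^{-1}$. By (S3) and compactness there are $\kappa_0,\gamma>0$ such that
\begin{equation}\label{e.gap}
\nu\{|X|\le\kappa_0\}\ge\vep_0\quad\Longrightarrow\quad h_\nu(\phi_1)-\int\Phi\,d\nu\le-3\gamma .
\end{equation}

Let $Q_n$ be the set of $y\in D$ such that $|X(\phi_jy)|\le\kappa_0$ for at least $\vep_0n$ integers $j\in[0,n]$. Take $\eta$ from Lemma~\ref{l.volume} and a maximal $(n,\eta)$-separated set $E_n\subset Q_n$. Then
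$$\Leb_D(Q_n)\le Ce^{\gamma n}Z_n,\qquad Z_n=\sum_{y\in E_n}e^{-\Phi_n(y)}.$$
Average the empirical measures of the points of $E_n$ with weights $e^{-\Phi_n}/Z_n$. The proof of the variational principle \cite[Theorem 9.10]{W} gives a limit $\nu$ of these averages with $\limsup\frac1n\log Z_n\le h_\nu(\phi_1)-\int\Phi\,d\nu$. This $\nu$ is supported on $\Lambda$ and satisfies the hypothesis of \eqref{e.gap}. Hence $\Leb_D(Q_n)\le Ce^{-\gamma n}$.

Now let $y\notin Q_n$, and put $a_j=\log^+(\kappa_0/|X(\phi_jy)|)$. An integer $t$ with $a_j\le\lambda(t-j)/4$ for all integers $0\le j\le t$ is $\kappa_0e^{-L}$-good. Consider a maximal run of $\ell$ consecutive integers in $[0,n]$ with $a_j>0$. On this run $a_j\le L\ell$, so it violates the condition for at most $(1+4L/\lambda)\ell$ values of $t$. A run starting at $0$ accounts for at most $C(D)$ further values. In total at most $n/4+C(D)$ times are excluded. So any $\kappa\le\kappa_0e^{-L}$ works.
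\end{proof}

\subsection{Branches}

On a section disk $D$, let $d_s$ be the pull-back of the intrinsic distance of $\phi_s(D)$.

\begin{lemma}\label{l.branch}
For each $\kappa'>0$ there are $\delta_0,\delta_1,t_1,C,\alpha>0$ with the following property. Let $p,q\in\Lambda$ satisfy $|X(p)|,|X(q)|\ge\kappa'$, and put $D=D_p(2\delta_0)$. Suppose that $t\ge t_1$ is $\kappa'$-good for $y\in D_p(\delta_0)$, and that $d(\phi_ty,q)\le\delta_1$.

Then $F=P_q\circ\phi_t$ maps a compact set $B\ni y$ in the interior of $D$ homeomorphically onto $D_q(\delta_0)$. With $\tau=t+\zeta_q\circ\phi_t$, we have for $z,z'\in B$ and $0\le s\le t$:
\begin{enumerate}[label=(\alph*)]
\item $|\tau(z)-t|\le1$ and $\phi_{\tau(z)}z\in W^s_{\rm loc}(Fz)$;
\item $|X(\phi_sz)|\ge\frac12|X(\phi_sy)|$, $\ d_t(z,z')\le1$, and
$$d_s(z,z')\le Ce^{-\lambda(t-s)/2}d_t(z,z');$$
\item $F$ and $F^{-1}$ are absolutely continuous. When $B$ is given the metric $d_t$, the maps $F$, $F^{-1}$, $\tau$ and $\log\Jac F$ are $\alpha$-H\"older with constant $C$.
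\end{enumerate}
\end{lemma}

We call $(B,F,\tau)$ a \emph{branch}.

\begin{proof}
Let $t$ be $\kappa'/2$-good for $z\in D$, and let $v\in T_zD$. Write $X_s=X(\phi_sz)$ and $v_s=D\phi_sv=N_s+\beta_sX_s$, with $N_s\perp X_s$. Sectional expansion gives
$$
\frac{|N_s|}{|X_s|}=\frac{|v_s\wedge X_s|}{|X_s|^2}\le Ce^{-\lambda(t-s)/2}|v_t\wedge X_t|.
$$
The variational equation gives
$$\beta_s'=\frac{\langle\nabla_{N_s}X,X_s\rangle+\langle N_s,\nabla_{X_s}X\rangle}{|X_s|^2},\qquad\text{so}\qquad|\beta_s'|\le2L\frac{|N_s|}{|X_s|}.$$
Also $|\beta_0|\le C|N_0|/|X_0|$, since $D$ makes a definite angle with $X$. Integrating, we obtain
\begin{equation}\label{e.back}
|v_s|\le Ce^{-\lambda(t-s)/2}\,|X_s|\,|v_t\wedge X_t|\qquad(0\le s\le t).
\end{equation}

Follow a path in $D$ of $d_t$-length at most $r$, starting at $y$. As long as $t$ is $\kappa'/2$-good along the path, \eqref{e.back} shows that each function $\log|X\circ\phi_s|$ varies by at most $Cr$. Choose $r\le1$ with $Cr<\log\frac32$. By continuity, $t$ is then $\kappa'/2$-good on the whole $d_t$-ball of radius $r$ about $y$, and the first inequality of (b) holds there. This ball has $d_0$-diameter at most $Ce^{-\lambda t/2}$. So it misses $\partial D$ if $t_1$ is large in terms of $\delta_0$. Minimizing paths between points of the concentric ball $B'$ of radius $r/3$ stay in it. Hence \eqref{e.back} gives all of (b) on $B'$.

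On $\phi_t(B')$ we have $|X|\ge\kappa'/2$, and \eqref{e.back} with $s=t$ shows that $\phi_t(B')$ makes a definite angle with $X$. Its saturation by short flow segments lies in a forward image of a horizontal disk, so it has a uniformly H\"older tangent bundle by (S2). Therefore this saturation contains a nearly flat horizontal disk of definite radius about $\phi_ty$. In flow-box coordinates on that disk, $\phi_t(B')$ is a uniformly Lipschitz graph over the space of orbits.

Choose $\delta_0$ and then $\delta_1$ small. The stable holonomy $H$ maps part of this horizontal disk onto a flow box over $D_q(\delta_0)$, and it commutes with the flow. In flow-box coordinates over $D$ and $D_q(\delta_0)$, the map $H\circ\phi_t$ is therefore
$$(z,s)\longmapsto(Fz,\ s+t-\tau(z)).$$
This defines $B\subset B'$. It gives (a), and by (S2) the H\"older bounds for $F^{\pm1}$ and $\tau$.

By Fubini's theorem, $\Jac F$ is the Jacobian of the displayed map. Up to the densities of the two fixed coordinate systems, it is the product of $\Jac H$ and the Jacobian of $\phi_t$ on $T_zD\oplus\mathbb RX$. The first factor is controlled by (S2). By (S2) and (b), the logarithm of the second factor varies between $z$ and $z'$ by at most $C\sum_{j\le t}d_j(z,z')^\alpha\le Cd_t(z,z')^\alpha$.
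\end{proof}

We will use the following \emph{uniqueness of lifts}. Consider two continuous maps $(h,\tau):D_q(\delta)\to D\times\mathbb R_+$, each satisfying $\phi_{\tau(z)}h(z)\in W^s_{\rm loc}(z)$. If they agree at one point, then they agree everywhere. Indeed, $(y,\tau)\mapsto\phi_\tau y$ is an immersion transverse to $W^s$ and of complementary dimension, so the set where they agree is open as well as closed.

\section{Construction of the tower}\label{s.tower}

\subsection{Letters and words}

Fix $\kappa$ as in Lemma~\ref{l.good}. Take it so small that every forward orbit which remains in $U\cap\{|X|<\kappa\}$ converges to a singularity. Apply Lemma~\ref{l.branch} with $\kappa'=\frac14\kappa e^{-L-\lambda}$.

Let $\delta<\min\{\delta_0,\delta_1\}$ be small. Cover $\Lambda\cap\{|X|\ge\kappa/2\}$ by open neighborhoods $O_1,\dots,O_N$ of points $q_1,\dots,q_N$ of this set, such that
$$O_j\subset B(q_j,\delta),\qquad P_{q_j}(O_j)\subset D_{q_j}(\delta/2).$$
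Put $D_j=D_{q_j}(\delta)$. For large $n$, the $O_j$ cover $\phi_n(U)\cap\{|X|\ge\kappa\}$.

Fix a large $n_0$. Suppose that an integer $n\ge n_0$ is $\kappa$-good for $y\in D_i$, and that $\phi_ny\in O_j$. Restrict the resulting branch to $B=F^{-1}(D_j)$. We call it a \emph{letter from $i$ to $j$ of time $n$} if
\begin{equation}\label{e.inside}
B\subset D_i\quad\text{and}\quad d_0(B,\partial D_i)\ge e^{-\lambda n/4}.
\end{equation}
For a letter $a$ we write $B_a,F_a,\tau_a$, and $h_a=F_a^{-1}:D_j\to D_i$. By uniqueness of lifts, distinct letters with the same $(i,j,n)$ have disjoint domains. So there are countably many letters, and a point lies in at most $N$ domains of a given time.

The maps $h_a$ involve holonomies and are only H\"older. To control their compositions we need the next lemma.

\begin{lemma}\label{l.words}
Let $\delta$ be small enough, and let $w=a_0\cdots a_{k-1}$ be a path of letters from $i$ to $j$. Put $h_w=h_{a_0}\circ\cdots\circ h_{a_{k-1}}$, and let $\tau_w$ be the sum of the corresponding times. For every $y\in h_w(D_j)$, the triple $(h_w(D_j),h_w^{-1},\tau_w)$ is the restriction of a branch through $y$ with $t=\tau_w(y)$.
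\end{lemma}

\begin{proof}
Put $y_0=y$, $y_{l+1}=F_{a_l}y_l$ and $s_l=\sum_{l'<l}\tau_{a_{l'}}(y_{l'})$. In this proof $o(1)$ refers to $\delta\to0$, uniformly in $w$ and $y$.

By Lemma~\ref{l.branch}(a,c), the point $\phi_{\tau_{a_l}(y_l)}y_l$ lies on the stable leaf of $y_{l+1}$, at distance $o(1)$. Summing a geometric series shows that $\phi_{s_l}y$ lies on the stable leaf of $y_l$, at distance $o(1)$. Then \eqref{e.dom} gives
$$|X(\phi_{s_l+s}y)|\ge\tfrac12|X(\phi_sy_l)|\qquad(s\ge0).$$
By Lemma~\ref{l.branch}(a,b), the time $\tau_{a_l}(y_l)$ is $2\kappa'$-good for $y_l$. It follows that $s_k$ is $\kappa'$-good for $y$. Also $d(\phi_{s_k}y,q_j)\le\delta_1$. So Lemma~\ref{l.branch} provides a branch through $y$. Its lift agrees with $(h_w,\tau_w\circ h_w)$ at $y_k$, hence on all of $D_j$.
\end{proof}

From now on $\delta$ is fixed.

\subsection{Exponential tails}

The domains of the letters overlap, so we decompose a density rather than a set. Let $\nu_i=f_i\Leb$ be the probability on $D_i$ whose density $f_i$ is proportional to $d_0(\cdot,\partial D_i)$. For a letter $a$ ending at $j=j(a)$, the measure $(h_a)_*\nu_j$ has density $\chi_a=(f_j\circ F_a)\Jac F_a$ on $B_a$, and zero elsewhere.

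\begin{proposition}\label{p.split}
For each $i$ there are weights $p_a>0$, indexed by the letters starting at $i$, such that
$$
\nu_i=\sum_a p_a\,(h_a)_*\nu_{j(a)},\qquad \sum_{\operatorname{time}(a)>n}p_a\le Ce^{-cn}.
$$
\end{proposition}

\begin{proof}
Fix a small $\epsilon<1/2N$ and put $f^{(0)}=f_i$. For the letters $a$ of time $n$, define inductively
$$
p_a=\epsilon\,\frac{\inf_{B_a}f^{(n-1)}}{\sup_{B_a}\chi_a},\qquad e_a=\frac{p_a\chi_a}{f^{(n-1)}},\qquad e_n=\sum_{\operatorname{time}(a)=n}e_a,
$$
and put $f^{(n)}=(1-e_n)f^{(n-1)}$. Then $0\le e_n\le1/2$, and
$$f^{(n)}=f_i-\sum_{\operatorname{time}(a)\le n}p_a\chi_a.$$
We must show that $\int f^{(n)}$ is exponentially small.

We claim that for every letter $a$ of time $n$,
\begin{equation}\label{e.reg}
|\log f^{(n-1)}(z)-\log f^{(n-1)}(z')|\le2\,d_n(z,z')^\alpha\qquad(z,z'\in B_a).
\end{equation}
Assume this for all times $k<n$, and let $a'$ be a letter of time $k$. By \eqref{e.reg} and Lemma~\ref{l.branch}(c), $e_{a'}$ is $\alpha$-H\"older for $d_k$ on $B_{a'}$, with constant $C\epsilon$. Here $C$ does not depend on $\epsilon$. The function $e_{a'}$ vanishes on $\partial B_{a'}$, and $d_k$ is a length metric. So the same bound holds on the whole disk. Since the overlap is at most $N$, the function $\log(1-e_k)$ is $\alpha$-H\"older for $d_k$ with constant $C\epsilon$.

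By \eqref{e.inside} and Lemma~\ref{l.branch}(b), $\log f_i$ is $Ce^{-\lambda n/4}$-Lipschitz for $d_n$ on $B_a$. This constant is at most $1$ when $n_0$ is large. Using Lemma~\ref{l.branch}(b) again, the left side of \eqref{e.reg} is at most
$$d_n(z,z')+C\epsilon\sum_{k<n}e^{-\alpha\lambda(n-k)/2}d_n(z,z')^\alpha.$$
This proves the claim for small $\epsilon$.

Now let $n$ be large. Suppose that $y$ is at distance at least $2e^{-\lambda n/16}$ from $\partial D_i$, and has at least $n/2$ times in $\{1,\dots,n\}$ which are $\kappa$-good. At least $n/4$ of these times $k$ satisfy $k\ge n/4$. For each of them the branch through $y$ has diameter at most $Ce^{-\lambda k/2}$, so it satisfies \eqref{e.inside} and defines a letter $a$. Since $F_ay\in D_{q_j}(\delta/2)$, bounded distortion and \eqref{e.reg} give $e_k(y)\ge c\epsilon$. Hence $f^{(n)}(y)\le(1-c\epsilon)^{n/4}f_i(y)$. By Lemma~\ref{l.good}, the remaining points have exponentially small measure.
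\end{proof}

\subsection{Proof of Theorem~\ref{m.tower}}

The weights $p_a$ define a Markov chain on $\{1,\dots,N\}$. Fix a recurrent state $i$. Let $\cA$ be the set of first-return paths $w$ from $i$ to $i$. Give each the product $p_w$ of its weights, and let $m$ be the corresponding Bernoulli measure. Iterating Proposition~\ref{p.split} gives $\nu_i=\sum_{w\in\cA}p_w(h_w)_*\nu_i$.

By Lemmas~\ref{l.words} and~\ref{l.branch}(b), the nested compact sets $h_{x_0}\circ\cdots\circ h_{x_n}(D_i)$ shrink exponentially to a point $\pi x$. Thus $\pi_*m=\nu_i$. Put $R(x)=\tau_{x_0}(\pi x)$. We check Definition~\ref{d.tower}, with a smaller $\lambda$.

The number of letters in a first return has a geometric tail. The time of each letter has an exponential moment, uniformly in the current state. By the Cauchy--Schwarz inequality the total time has an exponential moment, which is (I). Property (II) follows from Lemma~\ref{l.words}, Lemma~\ref{l.branch}(a) and (S1).

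If $x,y$ share $n$ symbols, then $\pi x$ and $\pi y$ lie in a branch with $t=R_n(x)$. So Lemma~\ref{l.branch}(b) gives the distance estimate in (III). By Lemma~\ref{l.branch}(c), $R(x)$ is a uniformly H\"older function of $\pi Tx$ once $x_0$ is fixed. This gives the estimate for $R$. For (IV), we may increase $t_0$ to an integer. We then apply Lemma~\ref{l.volume}, with $\gamma=\lambda/2$, to the section disk $\phi_{t_0}(D_i)$, and use that $\nu_i$ has bounded density.

Let $\mu_i$ be the measure carried by this tower. Its basin contains Lebesgue almost every point of $D_i$. The maps $h_a$ preserve basins. So, by Proposition~\ref{p.split}, almost every point of every $D_j$ lies in the basin of $\mu_i$ for some recurrent $i$. By absolute continuity, the same holds for almost every point of every $O_j$. An orbit in $U$ either enters some $O_j$ or converges to a singularity. The second alternative has zero volume, since the singularities are hyperbolic and are not sinks. Hence every physical measure supported on $\Lambda$ is one of the $\mu_i$. \qed

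\section{A general result on random time changes}\label{s.random}

Here $X$ is any $C^2$ vector field with a tower, and $\lambda,\eta$ are the constants of that tower.

\subsection{The measure $\PP$}

For each large $k$, say $k\ge k_0$, choose a maximal $2^{-k}$-separated set $Y_k\subset M$. For $y\in Y_k$ choose a smooth function $0\le\psi_{k,y}\le1$ which equals $1$ on $B(y,2\cdot2^{-k})$, is supported in $B(y,3\cdot2^{-k})$, and satisfies $\|\psi_{k,y}\|_{C^r}\le C_r2^{kr}$ for all $r$. Let $\omega_{k,y}$ be independent random variables with a common $C^\infty$ density supported in $[0,1]$. We define $\PP$ as the law of
$$\xi=\sum_{k\ge k_0}e^{-k^2}\sum_{y\in Y_k}\omega_{k,y}\,\psi_{k,y}.$$
The supports at each scale have bounded overlap. So the series converges in $C^\infty$, uniformly in $\omega$, and $\PP$ has compact support. For every $A>0$,
\begin{equation}\label{e.fourier}
|\EE\, e^{it\omega_{k,y}}|\le C_A|t|^{-A}.
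\end{equation}

Fix $\vep>0$ and put $\rho=1+\vep\xi$. Replace $T$ by the power given by Lemma~\ref{l.change}. In this section $\cL_s$ is the operator with roof $R^\rho$. The constants in \eqref{e.crude} and \eqref{e.LY} do not depend on $\xi$.

\subsection{Escaping from a given orbit}

\begin{lemma}\label{l.escape}
There is $c>0$ with the following property. Let $\delta$ be small, let $l\ge(\log\delta)^2$, and let $\Gamma$ be an orbit segment of duration at most $\delta^{-c}$. Then there is a set $\mathcal W$ of words of length $l$, with $\sum_{w\in\mathcal W}m[w]\le e^{-cl}$, such that the following holds. If $x=uwz$ with $|u|=|w|=l$ and $w\notin\mathcal W$, then for some $l\le i<2l$,
$$d(\phi_{R_i(x)}\pi x,\Gamma)>4\delta.$$
\end{lemma}

\begin{proof}
Put $t=|\log\delta|/2L$ and $q=\lceil|\log\delta|/\lambda\rceil$. Choose $t_0$ so that the bound in \eqref{e.shadow} is at most $\eta/4$ from time $t_0$ on. Mark points $p$ along $\Gamma$ at time intervals $\eta/4L$. Let $G$ be the union of the $q$-cylinders contained in one of the sets of (IV) given by $t_0$, $t$ and a marked point $p$. If $c$ and $\delta$ are small, then
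$$m(G)\le C\delta^{-c}\delta^{\lambda/2L}\le\delta^{\lambda/4L}.$$

Suppose that $d(\phi_{R_i(x)}\pi x,\Gamma)\le4\delta$. Then there is a marked $p$ with
$$d(\phi_{R_i(x)+s}\pi x,\phi_sp)\le\eta/4+4\delta^{1/2}\qquad(0\le s\le t).$$
If $\tilde x$ shares $q$ letters with $T^ix$, then $d(\pi\tilde x,\pi T^ix)\le C\delta$ by (III). So their orbits stay $C\delta^{1/2}$-close up to time $t$. Together with \eqref{e.shadow}, this gives $d(\phi_s\pi\tilde x,\phi_sp)\le\eta$ for $s\in[t_0,t]$. Hence $T^ix\in G$.

Let $\mathcal W$ consist of the words whose first $\lfloor l/q\rfloor$ consecutive blocks of length $q$ all define cylinders in $G$. Its measure is at most $(Cm(G))^{\lfloor l/q\rfloor}$, which is at most $e^{-cl}$ after decreasing $c$.
\end{proof}

\subsection{The second moment}

Let $K$ be a large constant. For an integer $j$ put $l=\lceil K\log j\rceil$, and
$$Z_j(b)=\sum_{|u|=l}\int\big|\cL_{ib}^{2l}1_{[u]}\big|\,dm .$$

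\begin{proposition}\label{p.moment}
There is $c>0$, independent of $K$, such that $\EE Z_j(b)\le e^{-cl}$ for all $j\ge j_0(K)$ and $b\in[j-2,j+2]$.
\end{proposition}

\begin{proof}
We have
$$\cL_{ib}^{2l}1_{[u]}(z)=\sum_{|w|=l}g_{2l}(uwz)\,e^{-ibR^\rho_{2l}(uwz)},$$
and $g_{2l}(uwz)\le Cm[u]m[w]$. Write $x=uwz$ and $x'=uw'z$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{e.second}
(\EE Z_j(b))^2\le C\sum_{u,w,w'}m[u]\,m[w]\,m[w']\int\Big|\EE\, e^{-ib(R^\rho_{2l}(x)-R^\rho_{2l}(x'))}\Big|\,dm(z).
\end{equation}

Put $k=\lfloor(\log j)^{1/3}\rfloor$ and $\delta=2^{-k}$. As $j\to\infty$ we have
$$e^{-k^2}\delta=j^{-o(1)},\qquad l=\delta^{-o(1)},\qquad l\ge(\log\delta)^2.$$
Let $\Gamma(x)$ be the orbit segment of $\pi x$ over the time interval $[0,R_{2l}(x)+l]$.

The law of $x'$ in \eqref{e.second} is comparable to $m$. So the terms with $R_{2l}(x')>l^2$ contribute at most $C^le^{-\lambda l^2}$. For the other $(u,w',z)$, apply Lemma~\ref{l.escape} to $\Gamma(x')$. The words $w\in\mathcal W$ contribute at most $Ce^{-cl}$.

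If $w\notin\mathcal W$, some point $p=\phi_{R_i(x)}\pi x$ with $i<2l$ is at distance more than $4\delta$ from $\Gamma(x')$. Choose $y\in Y_k$ within $\delta$ of $p$, and put $\psi=\psi_{k,y}$. Then $\psi$ vanishes on $\Gamma(x')$, and it equals $1$ on a piece of $\Gamma(x)$ of duration $\delta/L$. Use \eqref{e.roof} with $\tau=l$. The second integrals cancel, because $T^{2l}x=T^{2l}x'=z$. Since $\psi\ge0$, we obtain
$$R^\psi_{2l}(x)-R^\psi_{2l}(x')\ge\delta/L-C\delta^{-1}e^{-\lambda l}\ge\delta/2L.$$

The phase in \eqref{e.second} is an affine function of the independent variables $\omega$. The coefficient of $\omega_{k,y}$ has modulus at least $b\vep e^{-k^2}\delta/2L\ge j^{1/2}$. By \eqref{e.fourier}, the expectation is $O(j^{-A})$ for every $A$. In particular it is at most $e^{-l}$ for $j\ge j_0(K)$. Adding the three contributions proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{m.random}}

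Decrease $c$ so that $e^{-c}\ge\theta$, where $\theta$ belongs to the roof $R^\rho$. A function $v$ with $\|v\|\le1$ is within $\theta^l$ of a function bounded by $1$ and constant on $l$-cylinders. So $\|\cL_{ib}^{2l}v\|_{L^1}\le Z_j(b)+\theta^l$. By \eqref{e.LY},
$$\|\cL_{ib}^{3l}\|\le Cj^2\big(\theta^l+Z_j(b)\big)\qquad\text{for }b\in I_j=[j-2,j+2].$$

Choose $K$ large in terms of $c$. By Proposition~\ref{p.moment} and Markov's inequality, the event $\int_{I_j}Z_j>e^{-2cl/3}$ has probability at most $4j^{-cK/3}$. This is summable. By the Borel--Cantelli lemma, almost surely
$$\int_{I_j}\|\cL_{ib}^{3l}\|\,db\le e^{-cl/2}\quad\text{for all large }j.$$

By \eqref{e.crude}, \eqref{e.LY} and telescoping, the integrand is Lipschitz in $b$ with constant $Clj^3$. Its supremum on $I_j$ is therefore at most $C(lj^3e^{-cl/2})^{1/2}\le e^{-cl/5}$. This is the hypothesis of Proposition~\ref{p.criterion}, with $n=3l$. By Lemma~\ref{l.change}, $\mu^\rho$ is exponentially mixing for $X/\rho$. \qed

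\section{Applications}\label{s.app}

\begin{proof}[Proof of Theorem~\ref{m.main}]
The physical measures of $X/\rho$ in $\Lambda$ are the measures $\mu^\rho$, where $\mu$ is one of the finitely many physical measures of $X$ in $\Lambda$. So (I) follows from Theorems~\ref{m.tower} and~\ref{m.random}. Since $\PP$ has compact support in $C^\infty(M)$, letting $\vep\to0$ gives (II).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{m.anosov}]
Apply Theorem~\ref{m.main} with $\Lambda=M$ and $E^{cu}=\mathbb RX\oplus E^u$. If $X$ preserves a normalized volume $\mu$, then $\mu$ is ergodic, hence physical. The measure $\mu^\rho$ is a smooth volume close to $\mu$. By Moser's theorem, a diffeomorphism $C^\infty$ close to the identity takes $\mu^\rho$ to $\mu$. Conjugate $X/\rho$ by this diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.axiomA}]
It suffices to find a tower carrying $\mu$. By \cite{B,BR}, $\mu$ is the image, under a H\"older semi-conjugacy, of the suspension of a Gibbs measure on a transitive subshift of finite type. Denote this shift by $\sigma$ and its H\"older roof by $r$.

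Fix a symbol and an admissible past for it. Let $\cA$ be the set of first-return words to that symbol. The induced one-sided measure $m$ has a H\"older weight $\log g$, and the length of a return word has an exponential tail. For $x\in\Sigma$, let $\hat x$ be the sequence with the fixed past and with future $x$. Let $\pi x$ be the point it codes. If the word $x_0$ has length $N$, put
$$R(x)=\sum_{j<N}r(\sigma^j\hat x)+\sum_{j\ge0}\big(r(\sigma^{N+j}\hat x)-r(\sigma^j\widehat{Tx})\big).$$
After passing to a power of $T$ we have $R\ge1$. Properties (I)--(III) follow from the exponential tail and the H\"older continuity of the roof and the coding.

Every point coded with future $x$ converges exponentially to the orbit of $\pi x$, up to a bounded time shift. Hence the tower carries $\mu$. For the same reason, the measure in (IV) is bounded by a constant times the $\mu$-measure of boundedly many Bowen balls of radius $2\eta$ and length $t-O(1)$. For small $\eta$ these have exponentially small measure, by the Gibbs property. Indeed, the unique equilibrium state has positive entropy, so the pressure exceeds the largest invariant average of the potential.
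\end{proof}

\appendix
\section{Proof of Proposition~\ref{p.criterion}}

\noindent\emph{Step 1: high frequencies.} Take $j$ and $n$ as in the hypothesis. The function $\frac1n\log\|\cL_s^n\|$ is subharmonic on the rectangle $|\operatorname{Re}s|\le\sigma_0$, $|\operatorname{Im}s-j|\le2$. By \eqref{e.crude} it is bounded above there, independently of $j$. It is at most $-c$ on the imaginary axis.

Apply the maximum principle on each half of the rectangle, comparing with the harmonic measure of its imaginary side. We obtain $\sigma_1>0$, independent of $j$, such that the function is at most $-c/2$ for $|\operatorname{Re}s|\le\sigma_1$ and $|\operatorname{Im}s-j|\le1$. Since $n\le K\log j$, the Neumann series and \eqref{e.crude} give, for some $A$,
\begin{equation}\label{e.res}
\|(1-\cL_s)^{-1}\|\le|s|^A\qquad(|\operatorname{Re}s|\le\sigma_1,\ |\operatorname{Im}s|\text{ large}).
\end{equation}
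Negative frequencies follow by complex conjugation.

\smallskip
\noindent\emph{Step 2: bounded frequencies.} Suppose that $\cL_{ib}$ has spectral radius $1$ for some $b>0$. By quasi-compactness, $\cL_{ib}v=\beta v$ with $v\neq0$ and $|\beta|=1$. Then $|v|\le\cL_0|v|$, and integration shows that equality holds. So $|v|$ is constant. Equality in the triangle inequality gives $e^{-ibR}v=\beta\,v\circ T$. Hence $\cL_{ikb}v^k=\beta^kv^k$ for every $k$, which contradicts the hypothesis.

Near $s=0$ the leading eigenvalue of $\cL_s$ is $1-s\bar R+O(s^2)$, where $\bar R=\int R\,dm$. So, after decreasing $\sigma_1$, the resolvent $(1-\cL_s)^{-1}$ is holomorphic near the strip $|\operatorname{Re}s|\le\sigma_1$, apart from a simple pole at $0$. Its residue there is $v\mapsto\bar R^{-1}\int v\,dm$.

\smallskip
\noindent\emph{Step 3: the semiflow.} Let $v_1,v_2$ have Lipschitz norm at most $1$ on $M$. Put $V_i=v_i\circ\Pi$ and $\Gamma(t)=\int V_1\cdot V_2\circ S_t\,dm^R$. Define
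$$
a_s(x)=\int_0^{R(x)}e^{sr}V_1(x,r)\,dr,\qquad b_s(x)=\int_0^{R(x)}e^{-sr}V_2(x,r)\,dr.
$$
Split the Laplace transform of $\Gamma$ according to the number of times the roof is crossed. For small $\operatorname{Re}s>0$ this gives
$$\bar R\,\widehat\Gamma(s)=J(s)+\int(1-\cL_s)^{-1}(\cL_sa_s)\cdot b_s\,dm ,$$
where $J$ is the term with no crossing. By (I), $J$ and $b_s\in L^1(m)$ are bounded and holomorphic in the strip. By (I) and (III), $\cL_sa_s$ is holomorphic and $\|\cL_sa_s\|\le C(1+|s|)$. So $\widehat\Gamma$ extends to the strip with polynomial growth. Its only possible pole is at $0$, with residue $\Gamma_\infty=\int V_1\,dm^R\int V_2\,dm^R$.

Convolve $\Gamma$ with a smooth approximate identity supported in $[0,h]$, $h\le1$. Invert the Laplace transform and move the contour to $\operatorname{Re}s=-\sigma_1$. By \eqref{e.res}, the convolution equals $\Gamma_\infty+O(h^{-A-3}e^{-\sigma_1t})$. For $t\ge1$ it differs from $\Gamma(t)$ by $O(h)$, since $\int|V_2\circ S_{h'}-V_2|\,dm^R\le Ch$ for $0\le h'\le h$. Taking $h=e^{-\sigma_1t/(A+4)}$ gives $|\Gamma(t)-\Gamma_\infty|\le Ce^{-ct}$.

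\smallskip
\noindent\emph{Step 4: the flow.} By \eqref{e.semi} and Lemma~\ref{l.measure}, for every $\tau\ge0$,
$$
\int v_1\cdot v_2\circ\phi_t\,d\mu=\int(v_1\circ\phi_\tau\circ\Pi)\cdot(v_2\circ\phi_\tau\circ\Pi)\circ S_t\,dm^R+O(e^{-\lambda\tau}),
$$
and likewise for the two means. The functions $v_i\circ\phi_\tau$ have Lipschitz norm at most $e^{L\tau}$. By Step 3 the correlation is $O(e^{2L\tau-ct}+e^{-\lambda\tau})$, and we take $\tau=ct/4L$. Finally, a $C^\gamma$ function of norm $1$ is within $Ch^\gamma$ of a function of Lipschitz norm at most $C/h$. Choosing $h$ exponentially small gives the result for H\"older observables. \qed

\begin{thebibliography}{APPV}
\bibitem[AD]{AD} J. Aaronson and M. Denker, \emph{Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps}, Stoch. Dyn. 1 (2001).
\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti and M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).
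\bibitem[A]{A} V. Ara\'ujo, \emph{Finitely many physical measures for sectional-hyperbolic attracting sets and statistical stability}, Ergodic Theory Dynam. Systems 41 (2021).
\bibitem[AM1]{AM16} V. Ara\'ujo and I. Melbourne, \emph{Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor}, Ann. Henri Poincar\'e 17 (2016).
\bibitem[AM2]{AM17} V. Ara\'ujo and I. Melbourne, \emph{Existence and smoothness of the stable foliation for sectional hyperbolic attractors}, Bull. Lond. Math. Soc. 49 (2017).
\bibitem[AM3]{AM19} V. Ara\'ujo and I. Melbourne, \emph{Mixing properties and statistical limit theorems for singular hyperbolic flows without a smooth stable foliation}, Adv. Math. 349 (2019).
\bibitem[APPV]{APPV} V. Ara\'ujo, M. J. Pacifico, E. Pujals and M. Viana, \emph{Singular-hyperbolic attractors are chaotic}, Trans. Amer. Math. Soc. 361 (2009).
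\bibitem[B]{B} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).
\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[BW]{BW} O. Butterley and K. War, \emph{Open sets of exponentially mixing Anosov flows}, J. Eur. Math. Soc. 22 (2020).
\bibitem[CCE]{CCE} E. Catsigeras, M. Cerminara and H. Enrich, \emph{The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting}, Ergodic Theory Dynam. Systems 35 (2015).
\bibitem[D1]{D98} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[D2]{D00} D. Dolgopyat, \emph{Prevalence of rapid mixing II: topological prevalence}, Ergodic Theory Dynam. Systems 20 (2000).
\bibitem[FMT]{FMT} M. Field, I. Melbourne and A. T\"or\"ok, \emph{Stability of mixing and rapid mixing for hyperbolic flows}, Ann. of Math. 166 (2007).
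\bibitem[G]{G} L. Gossart, \emph{Flat traces for a random partially expanding map}, Nonlinearity 33 (2020).
\bibitem[KKM]{KKM} A. Korepanov, Z. Kosloff and I. Melbourne, \emph{Explicit coupling argument for non-uniformly hyperbolic transformations}, Proc. Roy. Soc. Edinburgh Sect. A 149 (2019).
\bibitem[LY]{LY} R. Leplaideur and D. Yang, \emph{SRB measures for higher dimensional singular partially hyperbolic attractors}, Ann. Inst. Fourier 67 (2017).
\bibitem[LL]{LL} M. Li and X. Liu, \emph{Thermodynamic formalism for singular flows}, arXiv:2604.26936.
\bibitem[Lia]{Liao} S. Liao, \emph{On $(\eta,d)$-contractible orbits of vector fields}, Systems Sci. Math. Sci. 2 (1989).
\bibitem[Liv]{Liv} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).
\bibitem[PYY]{PYY} M. J. Pacifico, F. Yang and J. Yang, \emph{Entropy theory for sectional hyperbolic flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021).
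\bibitem[P]{P} M. Pollicott, \emph{On the rate of mixing of Axiom A flows}, Invent. Math. 81 (1985).
\bibitem[R]{R} D. Ruelle, \emph{Flots qui ne m\'elangent pas exponentiellement}, C. R. Acad. Sci. Paris 296 (1983).
\bibitem[SYY]{SYY} Y. Shi, F. Yang and J. Yang, \emph{A countable partition for singular flows, and its application on the entropy theory}, arXiv:1908.01380.
\bibitem[T1]{T08} M. Tsujii, \emph{Decay of correlations in suspension semi-flows of angle-multiplying maps}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem[T2]{T18} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).
\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem[W]{W} P. Walters, \emph{An Introduction to Ergodic Theory}, Springer, 1982.
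\bibitem[Y]{Y} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. 110 (1999).
\end{thebibliography}

\end{document}
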